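\documentclass[aps,prl,onecolumn]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\la}{\lambda}
\newcommand{\prt}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\res}{\operatorname{Res}}

\begin{document}

\title{Kinetic equations for dense gases of colliding, decaying and
merging solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We derive rigorously the kinetic equations of dense soliton gases for
all flows of the focusing $n\times n$ AKNS hierarchy, which includes
the nonlinear Schr\"odinger (NLS) and $N$-wave equations. The
derivation starts from exact multi-soliton solutions with poles of any
bounded order. It holds for arbitrary phases, at all times, and at all
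densities below condensation. There is one distribution function for
each positive root of $su(n)$, and for $n=2$ the equation of El and
Kamchatnov is recovered. For $n\ge3$ pair collisions are not
sufficient: the equations acquire decay and fusion terms, which we find
explicitly. An exact three-wave solution shows that these terms are not
determined by the distribution functions, and that soliton velocities
can pass through infinity while the gas remains smooth.
\end{abstract}

\pacs{05.45.Yv}

\maketitle

A soliton of an integrable wave equation carries an eigenvalue $\la$ of
a linear spectral problem, and this eigenvalue survives every collision
\cite{nov}. When very many solitons are present, it is natural to follow
their distribution function $f(\la;x,t)$ instead of the wave field. The
equation for $f$ was found by Zakharov \cite{zakh} for a rarefied
Korteweg--de Vries (KdV) gas and by El \cite{el} for a dense one. El and
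Kamchatnov \cite{ek} observed that it can be obtained by adding up the
shifts produced by pair collisions. For the focusing NLS equation their
argument gives
\begin{equation}\label{EK}
f_t+(sf)_x=0,\qquad
s(\la)=-4\re\la+\frac1{\im\la}\int G(\la,\mu)f(\mu)
[s(\la)-s(\mu)]\,d\sigma(\mu),
\end{equation}
where $\sigma$ is a reference measure in the upper half-plane $\C_+$ and
$G(\la,\mu)=\ln|(\la-\bar\mu)/(\la-\mu)|$ is the Green function of
$\C_+$. They required $s$ to stay finite, and proposed that the procedure
extends to other integrable hierarchies.

Since then, Eq.~(\ref{EK}) has been obtained from a formal limit of
finite-gap solutions \cite{et}, its cold-gas reductions have been
integrated \cite{ekpz}, and its dispersion relations have been solved by
potential theory \cite{kt}. Derivations from the microscopic dynamics are
scarcer. They exist for hard rods \cite{bds} and the box-ball system
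\cite{cs}, and Aggarwal and Nicoletti \cite{an} have recently treated the
Toda lattice with random data of sufficiently small density. For wave
equations there are rigorous results on a trial soliton crossing a
special gas \cite{ggjmm} and on random NLS multi-solitons at fixed $x,t$
\cite{ggmn}. Doyon \cite{doy} has located the solitons of a KdV gas
without using randomness, leaving the passage to the kinetic equation at
a heuristic level.

In all these systems a soliton keeps its identity. This is no longer so
for spectral problems of higher order. In the three-wave interaction a
pump soliton can decay into two daughter solitons, and these can merge
\cite{zm}, so counting pair collisions cannot be the whole answer. In
this Letter we derive the kinetic equations for the $n\times n$ hierarchy
from its exact solutions, with such processes included. Theorem~1 locates
the solitons, Theorem~2 gives the equations, and Theorem~3 solves the
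initial value problem for gases without reactions.

Let $A\in\R^n$ and let $\Omega(\la)$ be a vector of $n$ real polynomials.
We identify vectors with diagonal matrices when convenient. The variables
$x,t$ are macroscopic, and $\ep\to0$ is the scale of a soliton width. The
hierarchy consists of the compatibility conditions of
\begin{equation}\label{lax}
\ep\Psi_x=(-i\la A+[A,u])\Psi,\qquad
\ep\Psi_t=(-i\Omega(\la)+\dots)\Psi,\qquad u=u^*,
\end{equation}
where the dots denote a polynomial in $\la$ of lower degree. The choice
$A=(1,-1)$, $\Omega=2\la^2A$ gives
$i\ep\psi_t+\ep^2\psi_{xx}+2|\psi|^2\psi=0$ for $\psi=2u_{12}$. The
choice $\Omega=\la B$ gives the $N$-wave equations
$\ep[A,u]_t-\ep[B,u]_x+[[A,u],[B,u]]=0$.

Multi-soliton solutions are obtained by dressing the vacuum
\cite{nov,tu}. Consider polar parts $\sum_{l=1}^d v_l\zeta^{-l}$,
$v_l\in\C^n$, with the orthonormal basis $\zeta^{-l}e_a$. A soliton is a
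point $\la_j\in\C_+$ together with a space $V_j$ of polar parts, of
dimension $d_j\le d$, which is invariant under multiplication by $\zeta$
(the constant term being dropped). An ordinary soliton has
$V_j=\C v/\zeta$. Given $N$ solitons with distinct $\la_j$, put
\[
\theta=\la Ax+\Omega(\la)t,\qquad E=e^{-i\theta/\ep},\qquad
b_j=\frac{\la-\la_j}{\la-\bar\la_j}.
\]
There is a unique product $M$ of factors $I+(b_j-1)\Pi$, with orthogonal
projectors $\Pi$, such that $\det M=\prod_jb_j^{d_j}$ and $\Psi=ME$ has
the property
\begin{equation}\label{reg}
\Psi(\la)\,v(\la-\la_j)\ \text{ is regular at }\la_j
\ \text{ for all }v\in V_j .
\end{equation}
The matrix $M$ is unitary for real $\la$, and $\Psi$ solves (\ref{lax})
with $u$ defined by $M=I-iu/\la+O(\la^{-2})$.

We describe the $j$th soliton by the vector $\nu_j(x,t)$ with components
\begin{equation}\label{nu}
\nu_{j,a}=\res_{\la=\la_j}\,(\Psi^{-1}\prt_\la\Psi)_{aa}.
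\end{equation}
By (\ref{lax}), $\ep\prt_x\nu_{j,a}=-i\res_{\la_j}(\Psi^{-1}A\Psi)_{aa}$
is a squared eigenfunction (eigenfunctions are also used to locate
solitons in \cite{an,bcsr}). For an isolated ordinary soliton,
$\nu_{j,a}=|(Ev)_a|^2/\|Ev\|^2$ with $E=E(\la_j)$. In the NLS case this
vector switches from $e_2$ to $e_1$ as $x$ passes the soliton. In a dense
gas $\nu_j$ is complex, and it is not evident that it defines a position
at all.

Next we specify the gas. Take the exterior product of an orthonormal
basis of $V_j$, and split it into components of weight
$m=(m_1,\dots,m_n)$, where $m_a$ is the number of factors of the form
$\zeta^{-l}e_a$. Denote the norms of these components by
$e^{y_{j,m}/\ep}$, and set
\begin{equation}\label{w}
w_j(\phi)=\max_m\,(y_{j,m}+m\cdot\phi),\qquad \phi\in\R^n .
\end{equation}
Such tropical functions are familiar from the theory of soliton graphs
\cite{kw}. For an ordinary soliton with $\|v\|=1$ we have
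$w_j=\max_a(\ep\ln|v_a|+\phi_a)$, so $w_j$ records the positions and
forgets the phases. Let $\sigma$ be a finite measure with compact support
$K\subset\C_+$. We assume that $\la_j\in K$, that $N=O(1/\ep)$, that $d$
is fixed, and that two conditions hold.

(A) The eigenvalues do not cluster:
\[
\lim_{L\to\infty}\limsup_{\ep\to0}\max_j\,
\ep\sum_{k\ne j}(G(\la_j,\la_k)-L)_+=0,\qquad
\lim_{L\to\infty}\sup_{\la\in K}\int(G(\la,\mu)-L)_+\,d\sigma(\mu)=0 .
\]

(B) The data have a limiting distribution: for all $\chi\in C(K)$ and
$\phi\in\R^n$,
\[
\ep\sum_j\chi(\la_j)\,w_j(\phi)\to\int\chi(\la)H(\la,\phi)\,d\sigma(\la),
\]
where $H$ is of class $C^1$ and has a bounded gradient.

Here $\nabla$ and $\prt_a$ act on $\phi$, and ``class $C^k$'' means that
the $\phi$-derivatives up to order $k$ are continuous on $K\times\R^n$.
The function $H$ is convex in $\phi$. Its differentiability says that no
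finite fraction of the solitons shares a kink of $w_j$, and this is what
we mean by the absence of condensation. No smallness is assumed.

Condition (A) holds almost surely for independent $\la_j$ with a bounded
density on a smooth arc or in a planar domain. Indeed, the mean of
$e^{(G-L)_+/2}$ then tends to $1$ uniformly as $L\to\infty$, and the
exponential Chebyshev inequality gives summable probabilities.

Write $G[h](\la)=\int G(\la,\mu)h(\mu)\,d\sigma(\mu)$. By (A), the
operator $G:L^\infty(\sigma)\to C(K)$ is the norm limit of the operators
with continuous kernels $\min(G,L)$, so it is compact. We also use the
positivity of the Green energy \cite{st}: $\int hG[h]\,d\sigma>0$ unless
$h=0$ almost everywhere. The whole evolution will be expressed through
the solution $\Phi(\la;x,t)\in\R^n$ of
\begin{equation}\label{Phi}
\Phi=\im\theta-G[\nabla H(\cdot,\Phi)].
\end{equation}
This is a vector analogue of the Lax--Levermore conditions \cite{ll} and
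of the fixed-point equation of H\"ubner and Doyon \cite{hd}.

{\it Lemma. For every $(x,t)$, Eq.~(\ref{Phi}) has exactly one solution
continuous on $K$. It depends continuously on $(x,t)$, and is $C^2$ in
$(x,t)$ if $H$ is of class $C^3$.}

Existence follows from Schauder's theorem, since $G$ is compact and
$\nabla H$ is bounded. For two solutions put
$h=\nabla H(\cdot,\Phi)-\nabla H(\cdot,\tilde\Phi)$. Convexity gives
$0\le\int h\cdot(\Phi-\tilde\Phi)\,d\sigma=-\int h\cdot G[h]\,d\sigma$,
so $h=0$ and $\Phi=\tilde\Phi$. Compactness and uniqueness give
continuity. The same energy argument shows that the linearization
$I+G\,\nabla^2H$ is injective. It is therefore invertible by the Fredholm
alternative, and the implicit function theorem applies. $\square$

Let $m_j(x,t)$ be a weight at which the maximum (\ref{w}) is attained for
$\phi=\Phi(\la_j;x,t)$. Let $g_j(x,t)\in[0,\infty]$ be the gap between
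the largest and the second largest term of that maximum.

{\it Theorem 1. Under (A) and (B) there is $c_0=c_0(n,d)>0$ such that the
following statements hold locally uniformly in $(x,t)\in\R^2$, whatever
the phases.

(a) Almost all gaps are open,
$\lim_{g\to0}\limsup_{\ep\to0}\ep\,\#\{j:g_j<g\}=0$, and for
$\chi\in C(K)$
\[
\ep\sum_j\chi(\la_j)\,m_j\to\int\chi\,\nabla H(\la,\Phi)\,d\sigma .
\]

(b) For fixed $g>0$ and all small $\ep$, every soliton with $g_j\ge g$
satisfies $|\nu_j-m_j|\le e^{-c_0g/\ep}$.

(c) The field satisfies
$\ep u\to2\diag\int\im\la\;\nabla H(\la,\Phi)\,d\sigma$.}

Thus $\nu_j$ is exponentially close to an integer vector, which changes
only where $\Phi(\la_j;x,t)$ meets a kink of $w_j$. This set is the
world-line of the soliton.

For the proof we let $(x,t)$ converge to an arbitrary point as
$\ep\to0$, which gives the local uniformity. The $w_j$ are uniformly
Lipschitz, so a partition of unity extends (B) to
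\begin{equation}\label{B2}
\ep\sum_jw_j(\phi(\la_j))\to\int H(\la,\phi(\la))\,d\sigma
\end{equation}
for continuous $\phi(\la)$, and also for uniformly convergent sequences
of such functions. Take $\phi=\Phi+\tau\chi e_a$. The left side is convex
in $\tau$ and has the subgradient $\ep\sum_j\chi(\la_j)m_{j,a}$ at
$\tau=0$. The limit is differentiable in $\tau$, so the subgradients
converge to its derivative. This is the second claim of (a).

If $g_j<g$, the two leading weights differ by at least $1$ in some
component $a$. Hence, at $\la_j$,
\[
w_j(\Phi+2ge_a)+w_j(\Phi-2ge_a)-2w_j(\Phi)\ge g .
\]
All such second differences are nonnegative, and (\ref{B2}) gives
\[
\limsup_{\ep\to0}\ep\,\#\{j:g_j<g\}\le\frac1g\sum_a\int
[H(\la,\Phi+2ge_a)+H(\la,\Phi-2ge_a)-2H(\la,\Phi)]\,d\sigma .
\]
The right side vanishes as $g\to0$ because $H$ is differentiable. This
proves (a).

To prove (b) we compare $M$ with the diagonal matrix $\Lambda$ with
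entries $\Lambda_a=\prod_kb_k^{m_{k,a}}$. Conjugation by Blaschke
products is a standard step in the analysis of finitely many solitons
\cite{dkkz}. Here the number of poles diverges, and the right product is
selected by (\ref{Phi}). Near $\la_j$ write $\zeta=\la-\la_j$ and
$\Lambda E=\zeta^{m_j}D(\la)$, with $D$ diagonal and invertible. Truncate
$G$ at the level $L$, apply (a) to the truncated kernel, and bound the
remainder by (A). This gives, uniformly in $j$,
\begin{equation}\label{D}
\ep\ln|D_a(\la_j)|=\im\theta_a(\la_j)
-\ep\sum_{k\ne j}m_{k,a}G(\la_j,\la_k)+O(\ep)=\Phi_a(\la_j)+o(1).
\end{equation}
Let $\Delta$ be the smaller of $1$ and the least distance between
eigenvalues, and put $r=\ep^2\Delta$. Condition (A) implies
$\ep\ln(1/r)\to0$. The logarithmic derivative of $D$ is
$O(1/(\ep\Delta))$ for $|\zeta|\le2r$, so
$\tilde D=D(\la)D(\la_j)^{-1}=I+O(\ep)$ in this disc.

Choose $\delta\to0$ so slowly that both $\ep\ln(1/r)$ and the error in
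(\ref{D}) are $o(\delta)$. Let $J=\{k:g_k<\delta\}$. Then $\ep|J|\to0$
by (a). Set
\begin{equation}\label{W}
b_J=\prod_{k\in J}b_k^{\,d},\qquad W=b_JM\Lambda^{-1}.
\end{equation}
The scalar factor removes the poles over which we have no control. The
matrix $W$ is unitary on $\R$, and $W(\infty)=I$, $\det W=b_J^n$. Its
only poles in $\C_+$ are at the $\la_j$ with $j\notin J$, and their order
is at most $d$.

We claim that these poles are exponentially weak. Fix $j\notin J$, write
$m=m_j$, and let $V=D(\la_j)V_j$. By (\ref{D}), the components of the
exterior product of $V$ with weights other than $m$ have relative size
$O(e^{-g_j/2\ep})$. Suppose first that they vanish for some invariant
space. That space is then preserved by all diagonal matrices, so it is a
direct sum over $a$ of spaces of dimensions $m_a$. Invariance under
$\zeta$ forces it to be
$V^m=\operatorname{span}\{\zeta^{-l}e_a:1\le l\le m_a\}$.

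We now use the {\L}ojasiewicz inequality \cite{bcr}: if $h_1,h_2$ are
continuous semialgebraic functions on a compact semialgebraic set, and
$h_1=0$ implies $h_2=0$, then $|h_2|\le C|h_1|^\gamma$ for some
$\gamma>0$. The invariant spaces of a given dimension, represented by
their orthogonal projectors, form such a set. Hence the distance from $V$
to $V^m$ is $O(e^{-4c_0g_j/\ep})$ for some $c_0(n,d)>0$. In particular,
for $m_a\ge1$ the space $V$ contains $\zeta^{-m_a}e_a+\rho_a$, with a
polar part $\rho_a$ of that size. For $m_a=0$ put $\rho_a=0$, and let
$\rho$ be the matrix with columns $\rho_a$. Since
$\Psi=b_J^{-1}W\zeta^m\tilde D\,D(\la_j)$, condition (\ref{reg}) shows
that
\begin{equation}\label{U}
U=W(I+T),\qquad T=\zeta^m\tilde D\rho\tilde D^{-1},
\end{equation}
is holomorphic for $|\zeta|\le2r$. On the annulus $r/2\le|\zeta|\le2r$,
\begin{equation}\label{T}
\|T\|\le Cr^{-d}e^{-4c_0g_j/\ep}\le e^{-2c_0g_j/\ep}
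\le\eta:=e^{-2c_0\delta/\ep}.
\end{equation}
By the choice of $\delta$, the number $\eta$ is smaller than any power of
$\ep$.

Let $S<\infty$ be the supremum of $\|W\|$ over $\C_+$ with the discs
$|\la-\la_j|<r$, $j\notin J$, removed. By (\ref{U}), the polar part of
$W$ at $\la_j$ equals that of $-WT$. Its coefficient of $\zeta^{-l}$ is
therefore at most $S\eta r^l$ in norm, and the whole polar part is at
most $dS\eta$ outside the disc. Subtract all the polar parts from $W$.
The difference is bounded and holomorphic in $\C_+$, and its norm on $\R$
is at most $1+NdS\eta$. The maximum principle gives $S\le1+2NdS\eta$,
that is,
\begin{equation}\label{S}
S\le1+O(N\eta).
\end{equation}
Only absolute values enter this estimate, which is why the phases play no
role.

It follows that $\|U\|\le2$ for $|\zeta|\le2r$, and $\|U'\|\le2/r$ on the
circle $|\zeta|=r$, where the prime denotes $\prt_\la$. On this circle
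$\det U=b_J^n\det(I+T)$ has winding number zero, so $U^{-1}U'$ is
holomorphic inside. Moreover, $\ep|J|\to0$ and (A) give
$\ep\sum_{k\in J}G(\la_j,\la_k)\to0$ uniformly in $j\notin J$. Hence
$|b_J|^{-1}$ and $\|U^{-1}\|$ are at most $e^{o(1)/\ep}$ on the circle.
From $\Psi=b_J^{-1}W\Lambda E$ we obtain
\[
\nu_{j,a}-m_{j,a}=\frac1{2\pi i}\oint_{|\zeta|=r}
(W^{-1}W'-U^{-1}U')_{aa}\,d\la .
\]
Since $W^{-1}W'=[(I+T)U^{-1}U'-T'](I+T)^{-1}$, the bound (\ref{T}) and
Cauchy's estimate for $T'$ show that the integrand is at most
$e^{(o(1)-2c_0g_j)/\ep}$. This proves (b).

For (c), write $W=I-iu_W/\la+\dots$. By (\ref{W}),
\[
u_W=u-2\sum_j\im\la_j\diag m_j+2d\sum_{k\in J}\im\la_k\,I .
\]
This matrix is Hermitian, and its trace is $o(1/\ep)$ because
$\det W=b_J^n$. The matrix $W$ is a product of $O(1/\ep)$ factors
$I+O(1/|\la|)$, so it is holomorphic and uniformly bounded for
$|\la|\ge C/\ep$. Therefore $W(iy)=I-u_W/y+O((\ep y)^{-2})$ for
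$y\ge2C/\ep$. Taking $y=\ep^{-3}$ and using (\ref{S}), we find that all
eigenvalues of $u_W$ exceed $-o(1)$. Together with the bound on the trace
this gives $\ep u_W\to0$, and (c) follows from (a). $\square$

Two remarks show the scope of the theorem. First, differentiability of
$H$ cannot be dropped. If $n=2$ and all $V_j$ equal $\C(1,1)/\zeta$, then
at $x=t=0$ we have $M=I+(\prod_jb_j-1)\Pi$, with $\Pi$ the projector onto
$(1,1)$. Hence $\nu_j=(\frac12,\frac12)$ for every $j$, and no soliton is
near an integer state.

Second, weak radiation is allowed in (a) and (b). Their proof needs only
that $M$ is bounded and holomorphic in $\C_+$, is bounded uniformly in
$\ep$ on $\R$, and has determinant $\prod_jb_j^{d_j}$ times a nonvanishing
factor of modulus $e^{o(1)/\ep}$ near $K$. For Schwartz solutions of the
NLS equation without real spectral singularities, the matrix of Jost
solutions has these properties if the mass of the radiation tends to zero
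\cite{nov}.

We now derive the kinetic equations. Let $\alpha=e_a-e_b$, $a<b$, run
over the positive roots of $su(n)$. We first show that every world-line
is labelled by a root. Up to $O(\ep)$,
\[
w_j(\phi)=\frac\ep2\ln\det\sum_ae^{2\phi_a/\ep}X_a ,
\]
where $X_a\ge0$ is the Gram matrix of the $a$th components of the basis
of $V_j$. The mixed second derivatives of the right side are nonpositive,
since they are negative multiples of
$\operatorname{tr}(X^{-1}X_aX^{-1}X_b)$, where $X$ is the matrix under
the determinant. Any limit $w$ of the $w_j$ is convex and piecewise
linear, and inherits this property. If $\nabla w$ jumps by $\gamma$ across
a wall, the Hessian there is a positive multiple of $\gamma\gamma^T$.
Thus $\gamma_a\gamma_b\le0$ for $a\ne b$, while $\sum_a\gamma_a=0$. It
follows that $\gamma$ is an integer multiple of a root.

The measure $-\prt_a\prt_bw$ counts the walls of type $\alpha=e_a-e_b$
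with this multiplicity. For $H$ of class $C^2$ their mean density is
therefore $\omega_\alpha=-\prt_a\prt_bH\ge0$. Since $\sum_a\prt_aH$ does
not depend on $\phi$, we have
\begin{equation}\label{hess}
\nabla^2H=\sum_\alpha\omega_\alpha\,\alpha\alpha^T .
\end{equation}
A world-line is crossed whenever $\Phi$ crosses a wall. Consequently the
density $f_\alpha$ and the flux $F_\alpha$ of solitons of type $\alpha$,
per unit of $\sigma/\ep$ and counted with orientation, are given by
\begin{equation}\label{fF}
f_\alpha\,dx-F_\alpha\,dt=\omega_\alpha(\la,\Phi)\,d(\alpha\cdot\Phi).
\end{equation}
To make the count unambiguous at vertices, displace the walls by a small
random vector with a smooth density. The mean number of crossings along a
path is then the integral of the smoothed $-\prt_a\prt_bw$ against
$d(\alpha\cdot\Phi)$. Summing over the gas by (B) and removing the
smoothing gives (\ref{fF}).

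{\it Theorem 2. Let $H$ be of class $C^3$, and put $p=\Phi_x$,
$q=\Phi_t$. For all $\la\in K$ and all $x,t$,}
\begin{gather}
p=A\im\la-\sum_\beta\beta\,G[f_\beta],\qquad
q=\im\Omega+\sum_\beta\beta\,G[F_\beta],\label{K1}\\
(\alpha\cdot p)\,F_\alpha+(\alpha\cdot q)\,f_\alpha=0,\label{K2}\\
\prt_tf_\alpha+\prt_xF_\alpha=R_\alpha,\label{K3}
\end{gather}
{\it where, for $\alpha=e_a-e_b$,}
\begin{equation}\label{Ra}
R_\alpha=\sum_{c\ne a,b}\prt_a\prt_b\prt_cH(\la,\Phi)\,
\big[(p_b-p_a)(q_c-q_a)-(p_c-p_a)(q_b-q_a)\big].
\end{equation}
{\it Moreover, as $\ep\to0$, in the sense of distributions,}
\begin{equation}\label{int}
\sum_b(A_a-A_b)|u_{ab}|^2\to
2\sum_\alpha\alpha_a\int\im\la\,f_\alpha\,d\sigma .
\end{equation}

Indeed, (\ref{hess}) and (\ref{fF}) give
$\prt_x\nabla H(\la,\Phi)=\sum_\beta\beta f_\beta$ and
$\prt_t\nabla H(\la,\Phi)=-\sum_\beta\beta F_\beta$. Differentiating
(\ref{Phi}) then yields (\ref{K1}). Equation (\ref{K2}) follows directly
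from (\ref{fF}), and so does
\[
\prt_tf_\alpha+\prt_xF_\alpha=\sum_c\prt_c\omega_\alpha\,
[q_c(p_a-p_b)-p_c(q_a-q_b)] .
\]
Because $\sum_c\prt_c\omega_\alpha=0$, we may replace $p_c,q_c$ by
$p_c-p_a$, $q_c-q_a$. The terms $c=a,b$ then vanish, and (\ref{Ra})
remains. Finally, the $1/\la$ term of (\ref{lax}) gives
$\ep\prt_xu_{aa}=\sum_b(A_a-A_b)|u_{ab}|^2$, so (\ref{int}) is the
$x$-derivative of Theorem~1(c). $\square$

Where $\alpha\cdot p\ne0$, a world-line of type $\alpha$ has the velocity
$s_\alpha=-\alpha\cdot q/\alpha\cdot p$, and $F_\alpha=s_\alpha f_\alpha$.
If all the velocities are finite and $\alpha\cdot A\ne0$,
Eqs.~(\ref{K1}) and (\ref{K2}) become
\begin{equation}\label{vel}
s_\alpha(\la)=-\frac{\alpha\cdot\im\Omega}{(\alpha\cdot A)\im\la}
+\sum_\beta\frac{\alpha\cdot\beta}{(\alpha\cdot A)\im\la}
\int G(\la,\mu)f_\beta(\mu)[s_\alpha(\la)-s_\beta(\mu)]\,d\sigma(\mu).
\end{equation}
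This is the pair-collision rule, with shifts weighted by scalar products
of roots, as in the nested Bethe ansatz. For the NLS equation there is a
single root, with $\alpha\cdot\alpha=\alpha\cdot A=2$, and the sum
(\ref{Ra}) is empty. We recover (\ref{EK}), together with
$|\psi|^2\to4\int\im\la\,f\,d\sigma$.

For $n\ge3$ the right side of (\ref{K3}) is a new effect. The bracket in
(\ref{Ra}) is antisymmetric in $a,b,c$. Hence each triple $a<b<c$
contributes equal amounts to the types $(ab)$ and $(bc)$, and the
opposite amount to the type $(ac)$. It describes the reaction
$(ac)\leftrightarrow(ab)+(bc)$.

When there are no reactions the system is closed, and its initial data
can be prescribed freely up to condensation. Let $\sigma$ have a bounded
density on a smooth arc or in a planar domain, and let $\mathcal R$ be a
set of positive roots with $\alpha\cdot A>0$. For $\alpha\in\mathcal R$
let $f^0_\alpha(\la,x)\ge0$ vanish for large $|x|$, with $f^0_\alpha$ and
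$\prt_xf^0_\alpha$ continuous on $K\times\R$. The other types are absent.
Call these data admissible if $\alpha\cdot p>0$ on $K\times\R$ for all
$\alpha\in\mathcal R$, with $p$ computed from (\ref{K1}).

{\it Theorem 3. For admissible data, Eqs.~(\ref{K1})--(\ref{K3}) with
$R_\alpha=0$ have a solution for all times which is the limit, in the
sense of Theorems 1 and 2, of multi-soliton solutions with arbitrary
phases. Any $C^1$ solution on $0\le t\le t_1$ with the same data, which
vanishes for large $|x|$ and stays admissible, coincides with it. If
$A_1>\dots>A_n$ and $\mathcal R$ consists of the simple roots
$e_a-e_{a+1}$, the solution is admissible for all times, so the
velocities of all types present stay finite.}

To prove this, let $N^0_\alpha=\int_{-\infty}^xf^0_\alpha\,d\xi$, and
define
\begin{equation}\label{Phi0}
\Phi^0=xA\im\la-\sum_{\alpha=e_a-e_b}
G\big[N^0_\alpha(\cdot,\infty)\,e_b+N^0_\alpha(\cdot,x)\,\alpha\big].
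\end{equation}
By admissibility, $x\mapsto\alpha\cdot\Phi^0(\la,x)$ is a diffeomorphism
of $\R$. Hence $N_\alpha^0=\mathcal N_\alpha(\la,\alpha\cdot\Phi^0)$ for
a function $\mathcal N_\alpha$ which is $C^2$ in its second argument.
Draw $\lfloor\ep^{-1}\sum_\alpha\iint f^0_\alpha\,d\sigma\,d\xi\rfloor$
independent triples $(\alpha,\la_j,\xi_j)$ with law proportional to
$f^0_\alpha\,d\sigma\,d\xi$, and take
\[
V_j=\C\,\big(e^{i\vartheta_j-\alpha\cdot\Phi^0(\la_j,\xi_j)/\ep}e_a
+e_b\big)/\zeta ,
\]
with any real $\vartheta_j$. Almost surely (A) holds, and the law of
large numbers gives (B) with
\[
\nabla H=\sum_{\alpha=e_a-e_b}\big[N^0_\alpha(\la,\infty)\,e_b
+\mathcal N_\alpha(\la,\alpha\cdot\phi)\,\alpha\big].
\]
Thus $\Phi^0$ solves (\ref{Phi}) at $t=0$, and (\ref{fF}) reproduces
$f^0_\alpha$. Third derivatives of $H$ with three distinct indices
vanish, so $R_\alpha=0$.

Given another solution, put $N_\alpha=\int_{-\infty}^xf_\alpha\,d\xi$.
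Define $\Phi$ by (\ref{Phi0}), with $N_\alpha$ in place of $N^0_\alpha$
and $\im\theta$ in place of $xA\im\la$. Then $\Phi_x=p$ and $\Phi_t=q$.
In the coordinates $(\alpha\cdot\Phi,t)$, Eq.~(\ref{K2}) says that
$N_\alpha$ is independent of $t$. Hence
$N_\alpha=\mathcal N_\alpha(\la,\alpha\cdot\Phi)$, so $\Phi$ solves
(\ref{Phi}), and the Lemma gives uniqueness.

For simple roots, fix $(x,t)$, put $\ell_a=p_a-p_{a+1}$, and let
$\omega_a$ be the density of the corresponding walls, with
$\omega_0=\omega_n=0$. Equation (\ref{K1}) is the case $\tau=1$ of
\[
\ell_a=(A_a-A_{a+1})\im\la-\tau G[\,2\omega_a\ell_a
-\omega_{a-1}\ell_{a-1}-\omega_{a+1}\ell_{a+1}].
\]
As in the Lemma, the solution is unique and continuous in
$\tau\in[0,1]$. It is positive at $\tau=0$, so it suffices to show that
if all $\ell_a\ge0$ on $K$, then all $\ell_a>0$ on $K$. Extend $\ell_a$
to $\C_+$ by the same formula. By the minimum principle it is nonnegative
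everywhere, and positive on a circle enclosing $K$. Its Laplacian is at
most $2\pi C\ell_a\sigma$, where $C=2\max\omega_a$. It follows by
mollification that $\ln(\ell_a+\delta)+CG[1]$ is superharmonic for every
$\delta>0$. The minimum principle inside the circle gives a positive
lower bound for $\ell_a+\delta$ which is independent of $\delta$.
$\square$

As an application, we solve exactly the problem of a decaying gas of pump
solitons. Take the three-wave system with $A=(1,\kappa,-1)$,
$|\kappa|<1$, and $B=(0,1,0)$. A free pump soliton $(13)$ is at rest, and
the daughters $(12)$ and $(23)$ have the velocities $1/(1-\kappa)$ and
$-1/(1+\kappa)$. Let $K$ be a circle in $\C_+$, and let $\sigma$ be the
balayage measure for which $G[1]=\im\la$ on $K$; it has a smooth positive
density. This choice takes the place of the delta functions of the cold
gas in \cite{ek}, and it gives an exact reduction.

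Fix $0<\rho<1$. Let $\varrho(\xi)\ge0$ be smooth, even, compactly
supported and equal to $\varrho_0=\rho/(1-\rho)$ for $|\xi|\le L$, and
let $Z=\int\varrho\,d\xi$. Let $P_0$ be the distribution function of a
smooth, compactly supported probability density. Draw
$\lfloor Z\sigma(K)/\ep\rfloor$ independent triples
$(\la_j,\xi_j,\tau_j)$ with law proportional to
$d\sigma\,\varrho\,d\xi\,dP_0$. Take $V_j=\C v/\zeta$, with arbitrary
phases and
\[
\ep\,(\ln|v_1|,\ln|v_2|,\ln|v_3|)=\im\la_j\,(-\xi_j,-\tau_j,\xi_j).
\]
Then (A) and (B) hold almost surely. Up to a function of $\la$ alone,
$H=\im\la\;h(\phi/\im\la)$, where $h$ is the smooth function
\[
h(\varphi)=\tfrac12Z(\varphi_1+\varphi_3)
+\iint\max(|X-\xi|,\,Y-\tau)\,\varrho(\xi)\,d\xi\,dP_0(\tau),
\]
with $X=(\varphi_1-\varphi_3)/2$ and
$Y=\varphi_2-(\varphi_1+\varphi_3)/2$. The substitution
$\Phi=\varphi(x,t)\im\la$ reduces (\ref{Phi}) to
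$\varphi+\nabla h(\varphi)=Ax+Bt$.

In the bulk of the gas, where $|X|+(Y-\tau)_+\le L$ for all $\tau$ in the
support of $dP_0$, the double integral equals
$\varrho_0X^2+\varrho_0\int(Y-\tau)_+^2\,dP_0$ plus a constant. Therefore
\begin{equation}\label{XY}
X=(1-\rho)x,\qquad
Y+3\varrho_0\int(Y-\tau)_+\,dP_0(\tau)=t+\kappa x+Z/2 .
\end{equation}
Put $P=P_0(Y)$ and $\Gamma=1-\rho+3\rho P$. Then
$Y_t=(1-\rho)/\Gamma$ and $Y_x=\kappa Y_t$, and (\ref{fF}) gives
\begin{equation}\label{sol}
\begin{gathered}
f_{13}=\rho(1-P),\qquad
f_{12}=\rho P\Big(1-\frac\kappa\Gamma\Big),\qquad
f_{23}=\rho P\Big(1+\frac\kappa\Gamma\Big),\\
F_{13}=0,\qquad F_{12}=-F_{23}=\frac{\rho P}\Gamma,\qquad
R_{12}=R_{23}=-R_{13}=\rho\,\prt_tP .
\end{gathered}
\end{equation}
The decayed fraction $P$ can be any smooth nondecreasing function of
$t+\kappa x$ which rises from $0$ to $1$ on a finite interval. Indeed,
given $P$, we find $Y$ by integrating $Y_t=(1-\rho)/\Gamma$, and then
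define $P_0$ by $P_0(Y)=P$. For large $L$ the bulk contains any
prescribed bounded region.

The solution (\ref{sol}) has two consequences. First, take $\kappa=0$ and
two different decay laws which vanish for $t\le1$, with the same
$\varrho$. For $t\le1$ we have $Y=t+Z/2\le\tau$ at every $x$, in the bulk
and outside it, so both gases are the same pure pump gas. Their densities
and fluxes agree on the whole line throughout the past, and differ
afterwards. Hence no closed evolution equation for the $f_\alpha$ exists
for general three-wave gases, even if memory is allowed. The missing
information lies in the exponentially small seeds $v_2$. It is retained
by $H$, and in terms of $H$ the evolution is determined by (\ref{Phi}).

Second, the daughter velocities are $s_{12}=1/(\Gamma-\kappa)$ and
$s_{23}=-1/(\Gamma+\kappa)$. If $\rho>1-\kappa$, then $s_{12}$ passes
through infinity when $P=(\rho+\kappa-1)/(3\rho)$. At this point $f_{12}$
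changes sign, while all densities and fluxes remain smooth. Along the
world-lines $X-Y=\mathrm{const}$ the time $t$ has a minimum there, so
daughter solitons are created in pairs of opposite orientation. The
finiteness condition of \cite{ek} thus fails in an uncondensed gas, but
Eqs.~(\ref{K1})--(\ref{K3}) continue to hold.

In conclusion, we have derived the kinetic equations of dense soliton
gases for the focusing $n\times n$ AKNS hierarchy directly from exact
solutions, with no assumption on the phases. The pair-collision rule
gives the correct velocities, but for $n\ge3$ it must be supplemented by
the reaction terms (\ref{Ra}) and by the orientation of world-lines. The
gas is specified here by its scattering data, with eigenvalues bounded
away from the real axis. Data for which $H$ has kinks are not covered.
These include condensates, and also vector NLS solitons with generic
polarizations, which all share a wall.

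\end{document}
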